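# Twisted Hilbert Spaces and the Approximation Property

Claude

*Autonomous unpublished manuscript*

## Introduction

This note answers the following question.

*Suppose that a Banach space $X$ has a closed subspace $Y$ such that $Y$ and $X/Y$ are both isomorphic to Hilbert spaces. Must $X$ have the approximation property?*

Such an $X$ is called a *twisted Hilbert space*. In 1975 Enflo, Lindenstrauss and Pisier [10] showed that $X$ need not be isomorphic to a Hilbert space, and as far as we know the question has been open since then. The answer is no: we construct a twisted Hilbert space which fails even the compact approximation property, and so has no basis. A second example has the metric compact approximation property but still fails the approximation property. We also show that any two infinite-dimensional spaces of nontrivial type have a twisted sum without the approximation property.

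There are two points of contact with Casazza and Jarchow [6]. Their main example is an $\ell_2$-sum of Figiel–Johnson renormings [11], chosen so that one constant blows up while another estimate survives every renorming. Our renormings of Euclidean spaces behave similarly, and what survives is the constant of the twisted sum. Their notion of self-induced compactness, which appears in Theorem 2 and Corollary 1, asks to cover compact sets by images of the unit ball under compact operators on the space itself. Our obstruction is carried by a compact operator between two twisted Hilbert spaces, and the further examples come from building this operator into other spaces.

## Twisted Sums

A Banach space $X$ has *AP* [*CAP*] if its identity can be approximated, uniformly on each compact set, by finite rank [compact] operators. It has *MCAP* if compact operators of norm at most one suffice. A *twisted sum* of $Y$ and $Z$ is a Banach space containing a copy of $Y$ with quotient isomorphic to $Z$; see [3] for the general theory. Scalars are complex until the last section, and inner products are linear in the first variable.

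By Johnson and Rosenthal [15], every separable space is a twisted sum of two spaces with finite-dimensional decompositions. So AP does not pass to twisted sums in general, but this argument gives no control over the two pieces. Godefroy and Saphar [13] obtain positive results when $Y^\perp$ is complemented in $X^*$; for reflexive $X$ this means that the sum splits. Szankowski [22], and recently Cai and Sun [4], constructed exact sequences in which the middle term and one end are isomorphic to $\ell_p$, $p\ne2$, while the other end fails AP. For $p=2$ only the middle term can fail, and it has little room to do so:

**Theorem A** ([10]). *Every twisted Hilbert space is superreflexive, and has type $2-\varepsilon$ and cotype $2+\varepsilon$ for all $\varepsilon>0$.*

The Kalton–Peck space $Z_2$ [17] has a basis. Morales and Suárez [18], building on Johnson and Szankowski [16], found a non-Hilbertian twisted Hilbert space all of whose subspaces have AP. Weak Hilbert spaces have AP [20], whereas asymptotically Hilbertian spaces need not [5].

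We need one fact from complex interpolation. Let $G$ be a finite-dimensional Hilbert space with norm $|\cdot|$, and let $\|\cdot\|_+$ and $\|\cdot\|_-$ be norms on $G$ which are dual to each other with respect to the inner product. Consider the bounded continuous functions $f:\{|\mathrm{Re}\,\zeta|\le1\}\to G$ which are holomorphic in the interior, and put
$$\|f\|=\max_{\pm}\ \sup_{s\in\mathbb R}\|f(\pm1+is)\|_\pm .$$

**Theorem B.** *For each $x\in G$, $\ \inf\{\|f\|:f(0)=x\}=|x|$.*

This is a standard consequence of Calderón's duality theorem [1, Corollary 4.5.2]. That theorem shows that the infimum is a self-dual norm, and $|\cdot|$ is the only such norm.

The next lemma is the renorming step. Differentiating an interpolation scale is the method of Rochberg and Weiss [21]. Here we choose the scale so that prescribed vectors become eigenvectors of the derivative. However distorted the renorming is, the constant stays 4.

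**Lemma.** *Let $W$ be a finite set of unit vectors spanning $G$, and let $\mu:W\to\mathbb R$ satisfy*
$$e^{\mu(w)-\mu(w')}\,|\langle w,w'\rangle|\le1\qquad(w,w'\in W).\tag{1}$$
*Then there is a homogeneous (in general nonlinear) map $\Omega:G\to G$ such that $\Omega w=\mu(w)w$ for $w\in W$ and*
$$|\langle\Omega x,x'\rangle-\langle x,\Omega x'\rangle|\le4|x|\,|x'|\qquad(x,x'\in G).$$

*Proof.* Put $\|x\|_+=\max_{w\in W}e^{-\mu(w)}|\langle x,w\rangle|$, and let $\|\cdot\|_-$ be the dual norm. For $w\in W$ we have $\|e^{\mu(w)}w\|_+\le1$ by (1), and $\|e^{-\mu(w)}w\|_-\le1$ by definition. Hence $f_w(\zeta)=e^{\mu(w)\zeta}w$ satisfies $\|f_w\|\le1$.

By (1), proportional elements of $W$ have the same value of $\mu$. Using Theorem B on each line which misses $W$, we can therefore extend $w\mapsto f_w$ to a homogeneous assignment $x\mapsto f_x$ with $f_x(0)=x$ and $\|f_x\|\le2|x|$. Set $\Omega x=f_x'(0)$. Then $\Omega w=\mu(w)w$.

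The function $h(\zeta)=\langle f_x(\zeta),f_{x'}(-\bar\zeta)\rangle$ is bounded and holomorphic. The map $\zeta\mapsto-\bar\zeta$ exchanges the two boundary lines, so $|h|\le4|x||x'|$ on these lines, and hence on the strip. Cauchy's estimate on the unit disc gives $|h'(0)|\le4|x||x'|$. Finally, $h'(0)=\langle\Omega x,x'\rangle-\langle x,\Omega x'\rangle$. QED

## The Spaces $X_t$

For $n\ge1$ let
$$k_n=3^{2^n},\qquad r_n=3k_n,\qquad\lambda_n=\tfrac14\log k_n=2^{n-2}\log3 .$$
Then $k_{n+1}=k_n^2$ and $r_{n+1}=r_nk_n$. Let $E_n=\ell_2^{r_n}$, and let $E$ be the algebraic orthogonal sum of the $E_n$. For a sesquilinear form $s$ on $E$, write $\mathrm{tr}_n\,s=r_n^{-1}\sum_e s(e,e)$, where $e$ runs through an orthonormal basis of $E_n$. The choice of basis does not matter.

Index the coordinates of $E_n$ by the field $\mathbb F$ with $r_n$ elements, and fix a nontrivial additive character $\psi$ of $\mathbb F$. For each $a\in\mathbb F$ the vectors
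$$r_n^{-1/2}\big(\psi(a\theta^2+b\theta)\big)_{\theta\in\mathbb F}\qquad(b\in\mathbb F)$$
form an orthonormal basis. By the formula for the modulus of a Gauss sum, vectors from different bases have inner product of modulus $r_n^{-1/2}$. These are the mutually unbiased bases of [24]. Select $2k_n$ of them and call them $\mathcal B_{l,\sigma}$, where $1\le l\le k_n$ and $\sigma=\pm1$.

Split the coordinates of $E_{n+1}$ into $k_n$ groups of size $r_n$, and let $J_l:E_n\to E_{n+1}$ be a coordinate isometry onto the $l$-th group. Let $I_n$ be the set of triples $\omega=(l,\sigma,\xi)$ with $\xi\in\mathcal B_{l,\sigma}$, and put
$$\xi_\omega=\xi,\qquad\eta_\omega=\sigma J_l\xi,\qquad u_\omega=\frac{\xi_\omega+\eta_\omega}{\sqrt2},\qquad v_\omega=\frac{\xi_\omega-\eta_\omega}{\sqrt2}.$$

These unit vectors satisfy
$$|\langle u_\omega,v_{\omega'}\rangle|\le k_n^{-1/2}\qquad(\omega,\omega'\in I_n),\tag{2}$$
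$$|\langle\eta_\omega,\xi_{\omega'}\rangle|\le k_n^{-1/2}\qquad(\omega\in I_n,\ \omega'\in I_{n+1}).\tag{3}$$
Indeed, $\langle u_\omega,v_{\omega'}\rangle=\frac12\langle\xi,\xi'\rangle(1-\sigma\sigma'\delta_{ll'})$. This vanishes if $(l,\sigma)=(l',\sigma')$, and has modulus at most $r_n^{-1/2}$ otherwise. For (3), note that $\eta_\omega$ has $\ell_1$-norm $r_n^{1/2}$, while the coordinates of $\xi_{\omega'}$ have modulus $r_{n+1}^{-1/2}$.

Let $\mathbb E_n$ denote the average over $\omega\in I_n$. For every sesquilinear form $s$,
$$\begin{aligned}\mathbb E_n\,s(u_\omega,v_\omega)=\mathbb E_n\,s(v_\omega,u_\omega)&=\tfrac12(\mathrm{tr}_n\,s-\mathrm{tr}_{n+1}\,s),\\ \mathbb E_n\,s(u_\omega,u_\omega)&=\tfrac12(\mathrm{tr}_n\,s+\mathrm{tr}_{n+1}\,s).\end{aligned}\tag{4}$$
To see this, observe that $s(\xi_\omega,\xi_\omega)$ and $s(\eta_\omega,\eta_\omega)$ have averages $\mathrm{tr}_n\,s$ and $\mathrm{tr}_{n+1}\,s$. The sum $\sum_{\xi\in\mathcal B_{l,\sigma}}s(\xi,J_l\xi)$ is a trace, so it does not depend on $\sigma$. Thus $s(\xi_\omega,\eta_\omega)$ has average zero, and so does $s(\eta_\omega,\xi_\omega)$.

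We apply the Lemma to $G_n=E_n\oplus E_{n+1}$, with the following vectors and values of $\mu$:

- $u_\omega$ for $\omega\in I_n$, with $\mu=\lambda_n$;
- $v_\omega$ for $\omega\in I_n$, with $\mu=-\lambda_n$;
- $\xi_\omega$ for $\omega\in I_{n+1}$ and, if $n>1$, $\eta_\omega$ for $\omega\in I_{n-1}$, all with $\mu=0$.

The first two families already span $G_n$. Condition (1) is trivial within each family. Between the first two it follows from (2), because $e^{2\lambda_n}=k_n^{1/2}$. Between either of them and the third, (3) bounds the inner products by $k_n^{-1/4}=e^{-\lambda_n}$. So the Lemma provides maps $\Omega_n:G_n\to G_n$.

Let $P_n$ be the orthogonal projection onto $G_n$, and define a homogeneous map $\Omega:E\to E$ by the finite sums
$$\Omega x=\sum_n\Omega_n(P_nx).$$
For $\omega\in I_n$, the projections of $u_\omega$ and $v_\omega$ to $G_{n-1}$ and $G_{n+1}$ are multiples of vectors with $\mu=0$ there. Their projections to the other $G_m$, $m\ne n$, vanish. Hence
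$$\Omega u_\omega=\lambda_nu_\omega,\qquad\Omega v_\omega=-\lambda_nv_\omega\qquad(\omega\in I_n).\tag{5}$$

For $x=(x_n)\in E$ and $-1\le t\le1$ put $|x|_t^2=\sum_n2^{-nt}|x_n|^2$, and let $H_t$ be the corresponding Hilbert space. From now on $0\le t\le1$. Then
$$\sum_n2^{-nt}|P_nx|^2\le3|x|_t^2,\qquad\sum_n2^{nt}|P_nx'|^2\le2|x'|_{-t}^2,$$
so the Lemma and the Cauchy–Schwarz inequality give
$$|\langle\Omega x,x'\rangle-\langle x,\Omega x'\rangle|\le4\sum_n|P_nx|\,|P_nx'|\le10\,|x|_t\,|x'|_{-t}.\tag{6}$$

We now form the twisted sum, using a variant of the Kalton–Peck formula [17]. On $D=E\oplus E$ consider the sesquilinear form
$$[(y,x),(y',x')]=\langle y,x'\rangle-\langle x,y'\rangle .$$
Write $jx=(x,0)$, $\kappa x=(0,x)$, $\gamma x=(\Omega x,x)$ and $q(y,x)=x$. For $z\in D$ put
$$\|z\|_t=|qz|_t+\sup\{|[z,\gamma x']|:x'\in E,\ |x'|_{-t}\le1\}.$$
From the definition and (6),
$$\|jy\|_t=|y|_t,\qquad|x|_t\le\|\gamma x\|_t\le11|x|_t,\tag{7}$$
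$$|[z,jx']|\le\|z\|_t|x'|_{-t},\qquad|[z,\gamma x']|\le\|z\|_t|x'|_{-t}.\tag{8}$$
Since $(y,x)=j(y-\Omega x)+\gamma x$, the expression $\|\cdot\|_t$ is finite. It is clearly a norm. Let $X_t$ be the completion of $D$ in this norm.

By (7), $j$ embeds $H_t$ isometrically in $X_t$, and the quotient norm on $D/jE=E$ lies between $|\cdot|_t$ and $11|\cdot|_t$. Thus
$$0\longrightarrow H_t\overset{j}{\longrightarrow}X_t\overset{q}{\longrightarrow}H_t\longrightarrow0$$
is exact, and $X_t$ is a separable twisted Hilbert space. By (8), each functional $[\,\cdot\,,z']$ with $z'\in D$ extends continuously to $X_t$.

The norms $\|\cdot\|_t$ decrease as $t$ increases. So the identity of $D$ induces contractions $\iota_{s,t}:X_s\to X_t$ for $s<t$. We write $\iota=\iota_{0,1}$.

The next proof telescopes traces in the manner of Enflo [9] and Davie [7]. The gain at step $n$ is only the logarithm of the dimension, which is why the dimension is roughly squared at each step.

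**Proposition 1.** *There are a compact set $K\subset X_0$, a constant $C$ and a linear functional $\tau$ on $\mathcal L(X_0,X_1)$ such that*

(a) $|\tau(T)|\le C\sup_{z\in K}\|Tz\|_1$ *for all $T$;*

(b) $\tau(\iota)=1$;

(c) $\tau(T)=0$ *if $T$ has finite rank;*

(d) $\tau(\iota S)=0$ *for every compact operator $S$ on $X_0$.*

*Proof.* Given $T:X_0\to X_1$, define three sesquilinear forms on $E$:
$$a_T(x,x')=[Tjx,jx'],\qquad c_T(x,x')=[T\kappa x,\kappa x'],$$
$$b_T(x,x')=[Tjx,\kappa x']-[T\kappa x,jx'].$$
Put $\tau_n(T)=\frac12\mathrm{tr}_n\,b_T$.

(a) Let $u=u_\omega$ and $v=v_\omega$ with $\omega\in I_n$. By (5), $\gamma u=\lambda_nju+\kappa u$ and $\gamma v=-\lambda_njv+\kappa v$. Therefore
$$[T\gamma u,\gamma v]=-\lambda_n^2a_T(u,v)+\lambda_nb_T(u,v)+c_T(u,v),$$
$$[T\gamma v,\gamma u]=-\lambda_n^2a_T(v,u)-\lambda_nb_T(v,u)+c_T(v,u).$$
Subtract and average. By (4) the terms with $a_T$ and $c_T$ cancel, leaving
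$$\mathbb E_n\big([T\gamma u_\omega,\gamma v_\omega]-[T\gamma v_\omega,\gamma u_\omega]\big)=2\lambda_n\big(\tau_n(T)-\tau_{n+1}(T)\big).$$
Both $|u_\omega|_{-1}$ and $|v_\omega|_{-1}$ are at most $2^{(n+1)/2}$. So (8) yields
$$|\tau_n(T)-\tau_{n+1}(T)|\le\frac{2^{(n+1)/2}}{\lambda_n}\max_{\omega\in I_n}\max\{\|T\gamma u_\omega\|_1,\|T\gamma v_\omega\|_1\}.$$

Let $K$ consist of $0$, the vectors $je$ and $\kappa e$ for $e$ in an orthonormal basis of $E_1$, and all vectors $n^{-1}\gamma u_\omega$ and $n^{-1}\gamma v_\omega$ with $n\ge1$, $\omega\in I_n$. By (7), $K$ is compact in $X_0$. Since $\sum_nn2^{(n+1)/2}/\lambda_n<\infty$, the limit $\tau(T)=\lim_n\tau_n(T)$ exists and satisfies (a).

(b) We have $b_\iota(x,x')=2\langle x,x'\rangle$, so $\tau_n(\iota)=1$ for all $n$.

(c) If $T$ has rank one and its range lies in $D$, then $b_T$ vanishes on $E_n\times E_n$ for large $n$. So $\tau(T)=0$. The general case follows because $D$ is dense in $X_1$ and $\tau$ is norm continuous.

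(d) Put $T=\iota S$. For $u=u_\omega$, $\omega\in I_n$, expanding $\gamma u$ gives
$$b_T(u,u)=[Sju,\gamma u]-[S\gamma u,ju].$$
By (7), the vectors $Sju$ and $S\gamma u$ lie in one compact subset of $X_0$, independent of $n$ and $\omega$. By (8), the functionals $[\,\cdot\,,\gamma u]$ and $[\,\cdot\,,ju]$ have norm at most one on $X_0$. They vanish at any given point of $D$ once $n$ is large, so they tend to zero uniformly on compact sets. Hence, by (4),
$$\tau_n(T)+\tau_{n+1}(T)=\mathbb E_n\,b_T(u_\omega,u_\omega)\longrightarrow0 .$$
Thus $\tau(T)=0$. QED

**Theorem 1.** *There is a separable twisted Hilbert space which fails CAP. In particular, it fails AP and is not isomorphic to a complemented subspace of a space with a basis.*

*Proof.* For every compact operator $S$ on $X_0$, Proposition 1 gives
$$1=\tau(\iota-\iota S)\le C\sup_{z\in K}\|z-Sz\|_0 .$$
So $X_0$ fails CAP. QED

## Covering Compact Sets

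Following [6], say that $X$ has *property* $(\mathcal K)$ if every compact subset of $X$ lies in $\overline{v(B_X)}$ for some compact operator $v$ on $X$. It has *property* $(\overline{\mathcal F})$ if $v$ can be taken in $\overline{\mathcal F}(X)$, the norm closure of the finite rank operators. These properties connect approximation in $X$ with left approximate identities (LAIs, not assumed bounded) in the algebras $\mathcal K(X)$ and $\overline{\mathcal F}(X)$.

**Theorem C** (Dixon [8]; see [6]).

(a) *A space with MCAP has property $(\mathcal K)$.*

(b) *If $X$ has $(\mathcal K)$ and $\mathcal K(X)$ has a LAI, then $X$ has CAP. If $X$ has $(\overline{\mathcal F})$ and $\overline{\mathcal F}(X)$ has a LAI, then $X$ has AP.*

We first record that our obstruction is carried by a compact operator.

**Proposition 2.**

(a) *The operators $\iota_{s,t}$ are compact for $0\le s<t\le1$.*

(b) *Every Banach space through which $\iota$ factors fails AP.*

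*Proof.* (a) Let $z\in D$ with $\|z\|_s\le1$, and fix $N$. Write $qz=x'+x''$, where $x'$ is the component in $E_1\oplus\dots\oplus E_N$. Then $z=\gamma x'+\gamma x''+jy$ for some $y\in E$, and $|y|_s\le23$ by (7). Split $y=y'+y''$ in the same way.

The vector $\gamma x'+jy'$ lies in a bounded subset of a finite-dimensional space depending only on $N$. The remainder satisfies
$$\|\gamma x''+jy''\|_t\le34\cdot2^{-N(t-s)/2}.$$
So the image of the unit ball is totally bounded.

(b) Suppose that $\iota=BA$ with $A:X_0\to X$ and $B:X\to X_1$. For a finite rank operator $S$ on $X$, Proposition 1 gives
$$1=\tau(BA-BSA)\le C\|B\|\sup_{x\in A(K)}\|x-Sx\|.$$
Since $A(K)$ is compact, $X$ fails AP. QED

We now make this compactness self-induced, by turning the maps $\iota_{s,t}$ into operators on a single space. The device of shifting along a scale of norms is due to Willis [23].

**Theorem 2.** *There is a separable twisted Hilbert space which has MCAP, and hence property $(\mathcal K)$, but fails AP.*

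*Proof.* Let $\mathcal X$ be the completion of the space of step functions $F:[0,1)\to D$ under the norm
$$\|F\|=\Big(\int_0^1\|F(t)\|_t^2\,dt\Big)^{1/2}.$$
The integrand is measurable because $t\mapsto\|z\|_t$ is monotone. By (7), the functions with values in $jE$ span a Hilbert space. The quotient norm of an $E$-valued step function $x(\cdot)$ lies between $(\int|x(t)|_t^2\,dt)^{1/2}$ and 11 times this number. So $\mathcal X$ is a separable twisted Hilbert space.

The map $X_0\to\mathcal X$ which sends $z\in D$ to the constant function $z$ is a contraction. So is the map $\mathcal X\to X_1$ given by $F\mapsto\int_0^1F$. Their composition is $\iota$, so $\mathcal X$ fails AP by Proposition 2(b).

For $m\ge3$ let $\Delta_l=[(l-1)/m,\,l/m)$, and define
$$R_mF=\sum_{l=1}^{m-2}\mathbf 1_{\Delta_{l+2}}\cdot m\int_{\Delta_l}F(s)\,ds .$$
For $t\in\Delta_{l+2}$ we have $\|R_mF(t)\|_t\le m\int_{\Delta_l}\|F(s)\|_s\,ds$. Hence $\|R_m\|\le1$ by the Cauchy–Schwarz inequality. The $l$-th summand factors through $\iota_{l/m,(l+1)/m}$, so $R_m$ is compact.

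If $F$ is a step function, then $R_mF=F$ outside a set of measure $O(1/m)$, and the values of $R_mF$ stay in a fixed bounded finite-dimensional set. So $R_mF\to F$. It follows that $R_m$ tends to the identity uniformly on compact subsets of $\mathcal X$. QED

Casazza and Jarchow force property $(\overline{\mathcal F})$ by adding $\ell_1$ as a summand. Theorem A rules this out for twisted Hilbert spaces, but a sum of finite-dimensional spaces in the style of Johnson [14] can take its place.

**Corollary 1.** *There is a twisted Hilbert space $V$ which has property $(\overline{\mathcal F})$ and fails CAP. Neither $\mathcal K(V)$ nor $\overline{\mathcal F}(V)$ has a LAI.*

*Proof.* Let $D_m\subset X_0$ consist of the pairs $(y,x)$ with $x\in E_1\oplus\dots\oplus E_m$ and $y\in E_1\oplus\dots\oplus E_{m+1}$. It contains $\gamma x$ for each such $x$. By (7), $D_m$ has a Hilbert subspace whose quotient is 11-isomorphic to a Hilbert space.

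Let $V$ be the $\ell_2$-sum of $X_0$ and all the $D_m$, each $D_m$ being repeated infinitely often. Then $V$ is a twisted Hilbert space. It fails CAP, since $X_0$ is complemented in it.

Call a subspace of $V$ *standard* if it is the sum of some $D_m\subset X_0$ and finitely many of the other summands. The standard subspaces are directed by inclusion and have dense union. Given a compact set $L\subset V$, choose standard subspaces $F_0\subset F_1\subset\cdots$ with $\mathrm{dist}(z,F_k)<4^{-k}$ for all $z\in L$. Then there is an $M$ such that each $z\in L$ can be written as $z=\sum_kz_k$ with $z_k\in F_k$ and $\|z_k\|\le M4^{-k}$.

Choose pairwise disjoint finite groups of the finite-dimensional summands whose sums $F_k'$ are isometric to $F_k$. Let $Q_k$ be the coordinate projection onto $F_k'$ followed by such an isometry. Then $v=2M\sum_{k\ge0}2^{-k}Q_k$ belongs to $\overline{\mathcal F}(V)$. If $z_k'\in F_k'$ corresponds to $z_k$, then $\sum_k(2M)^{-1}2^kz_k'$ lies in $B_V$ and is mapped by $v$ to $z$.

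So $V$ has $(\overline{\mathcal F})$, and hence $(\mathcal K)$. The last assertion follows from Theorem C(b). QED

Proposition 2 also lets us replace Hilbert space by other spaces. The next result combines theorems of Figiel and Tomczak-Jaegermann [12] and of Pisier [19].

**Theorem D.** *Every infinite-dimensional Banach space $Z$ of nontrivial type contains uniformly complemented $\ell_2^N$'s. That is, there is an $M$ such that for each $N$ there are operators $\alpha:\ell_2^N\to Z$ and $\beta:Z\to\ell_2^N$, of norm at most $M$, with $\beta\alpha=I$.*

Cabello Sánchez and Castillo [2] used such subspaces to produce twisted sums which do not split. We obtain twisted sums without AP.

**Theorem 3.** *Let $Y$ and $Z$ be Banach spaces containing uniformly complemented $\ell_2^N$'s, for instance any two infinite-dimensional spaces of nontrivial type. Then some twisted sum of $Y$ and $Z$ fails AP.*

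*Proof.* We first find uniformly bounded operators $\alpha_n:E_n\to Z$ and $\beta_n:Z\to E_n$ such that $\beta_n\alpha_n=I$ and $\beta_m\alpha_n=0$ for $m\ne n$. Suppose that they have been chosen for $m<n$, and take $\alpha,\beta$ as in Theorem D with $N\ge r_n+2\sum_{m<n}r_m$. Choose an $r_n$-dimensional subspace of $\ell_2^N$ which, for all $m<n$, lies in $\ker(\beta_m\alpha)$ and is orthogonal to $\beta\alpha_m(E_m)$. Identify it with $E_n$. Let $\alpha_n$ be the restriction of $\alpha$ to it, and let $\beta_n$ be $\beta$ followed by the orthogonal projection onto it.

For $s\in\{0,\frac12\}$, the formulas
$$x\mapsto\sum_n2^{-ns/2-n/8}\alpha_nx_n,\qquad\zeta\mapsto\big(2^{ns/2+n/8}\beta_n\zeta\big)_n$$
define bounded operators $H_s\to Z\to H_{s+1/2}$ whose composition is the inclusion. The same argument applies to $Y$. So we have factorizations of the inclusions
$$H_0\overset{c}{\longrightarrow}Z\overset{b}{\longrightarrow}H_{1/2},\qquad H_{1/2}\overset{a}{\longrightarrow}Y\overset{a'}{\longrightarrow}H_1 .$$

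Form the pull-back and then the push-out:
$$P=\{(z,\zeta)\in X_{1/2}\oplus Z:qz=b\zeta\},\qquad X=(Y\oplus P)\big/\{(ah,(-jh,0)):h\in H_{1/2}\}.$$
As usual [3], $P$ is a twisted sum of $H_{1/2}$ and $Z$, and $X$ is a twisted sum of $Y$ and $Z$.

Map $X_0$ to $X$ by sending $z$ to the class of $(0,(\iota_{0,1/2}z,\,cqz))$. Map $X$ to $X_1$ by
$$(y,(z,\zeta))\mapsto ja'y+\iota_{1/2,1}z .$$
The first map is well defined because $bc$ is the inclusion, and the second because $a'a$ is. Their composition is $\iota$, so $X$ fails AP by Proposition 2(b). QED

In particular, the case left open by the results of [22] and [4], in which the middle term fails, also occurs.

**Corollary 2.** *For every $1<p<\infty$ there is a Banach space without AP which has a subspace isomorphic to $\ell_p$ with quotient isomorphic to $\ell_p$.*

## Loose Ends

The construction leaves the following questions unanswered.

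(a) Does every subspace of the Kalton–Peck space $Z_2$ have AP?

(b) Does $X_0$, or any other twisted Hilbert space, fail property $(\mathcal K)$ or property $(\overline{\mathcal F})$?

(c) Does every separable twisted Hilbert space with AP have a basis?

Some hypothesis is needed in Theorem 3. Every twisted sum of $\ell_1$ with itself splits by the lifting property, and every twisted sum of $c_0$ with itself splits by Sobczyk's theorem. So the range of $p$ in Corollary 2 cannot be extended to these two spaces.

All the results hold for real scalars as well. If $S$ is real-linear, then
$$z\mapsto\tfrac12\big(Sz-iS(iz)\big)$$
is complex-linear, and it is compact or of finite rank whenever $S$ is. It approximates the identity, or $\iota$, on $K$ whenever $S$ does so on $K\cup iK$. Hence Theorem 1 and Proposition 2(b) remain true for the underlying real spaces, and the remaining proofs apply without change.
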